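\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\cyc}{\mathrm{cyc}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\title{The $RO(G)$ dual Steenrod algebra of an arbitrary finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
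We extend Milnor's description of the dual Steenrod algebra to every finite group $G$ and every prime $p$. Ring maps out of $H\underline{\F}_p$ are classified by classes on $B_GC_p$ with a simple pole that are invariant under scalars and satisfy Arnold's three term relation. This presents $H\underline{\F}_p\wedge H\underline{\F}_p$, with its product and coproduct, by one primitive generator parametrized by $B_GC_p$ and one quadratic relation. For $p$-groups we also split it into finite modules cut out of products of lens spaces. This yields a coaction and an Adams spectral sequence with algebraic $E_2$ page, despite the failure of flatness.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Milnor's computation of the dual Steenrod algebra \cite{Mil58} underlies much of stable homotopy theory. Its genuine equivariant analogue has proved hard to obtain, even for the cyclic $2$-groups that appear in the solution of the Kervaire invariant problem \cite{HHR16}. The object to be described is $H\wedge H$, where $H$ is the Eilenberg-MacLane $G$-spectrum of the constant Mackey functor $\underline{\F}_p$.

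For $G=C_2$ the answer is due to Hu-Kriz \cite{HK01}, and it is free over the homology of a point. For $G=C_p$ with $p$ odd it was found in \cite{SW21} and \cite{HKSZ22}, and it is no longer free. For larger groups there are partial results. Sankar \cite{San19} splits $H\wedge H$ additively, for $p$-groups, into Steinberg summands of the infinite complexes $B_GC_p^n$. Hill-Hopkins \cite{HH26} set up a spectral sequence for $C_{2^n}$, Pan \cite{Pan26} computes the integer graded Steenrod algebra of $C_{p^n}$, and \cite{BWZZ25} constructs families of operations for all finite groups.

Milnor and Hu-Kriz both read off their generators from the coaction on the cohomology of $B_GC_p$. For the trivial group and $p=2$ this cohomology is $\F_2[y]$ and the coaction is
\[
y\mapsto \sum_i \xi_i\, y^{2^i}.
\]
Georgakopoulos \cite{Geo21} computed the cohomology of $B_{C_4}\Sigma_2$ and proved that it is not flat over the homology of a point. So there is no basis in which to expand such a formula, and he questioned whether there is a coaction at all.

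We show that $B_GC_p$ nevertheless determines the dual Steenrod algebra, for every finite group. Two changes to the classical method are needed. First, we do not expand: the whole power series is treated as one generator. Second, we replace the coordinate $y$ by its reciprocal $\omega=1/y$. The reciprocal makes sense for every $G$ and $p$, as a nullhomotopy of the transfer $B_GC_{p+}\to S^0$. The additivity of $y$ then turns into the relation
\begin{equation}\label{Arnold}
\omega_\alpha\omega_\beta+\omega_\beta\omega_\gamma+\omega_\gamma\omega_\alpha=0,
\end{equation}
where subscripts denote pullback along three pairwise independent characters of $C_p\times C_p$ with sum zero. This is Arnold's relation for logarithmic differential forms, so we call such classes \emph{logarithmic forms} (Definition \ref{DefForm}).

Our main result, Theorem \ref{Universal}, is that for a homotopy commutative ring $G$-spectrum $R$,
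\[
\{\text{homotopy ring maps }H\to R\}\;\cong\;\{\text{logarithmic forms on }R\}.
\]
If $G$ is not a $p$-group we must also assume that the geometric fixed points of $R$ are concentrated at $p$-subgroups, as those of $H$ are. Correspondingly, $H\wedge H$ is generated as a commutative $H$-algebra by one scalar invariant class $\tau:\Sigma B_GC_{p+}\to H\wedge H$, subject to the relation that $\omega+\tau$ satisfy \eqref{Arnold}. Its structure maps are given by
\[
\eta_R(\omega)=\omega+\tau,\qquad \Delta(\tau)=\tau\otimes1+1\otimes\tau
\]
(Theorem \ref{Presentation}). The presentation is split exact, so it passes to $RO(G)$-graded homotopy with no flatness hypothesis.

We also settle the question of the coaction. Let $G$ be a $p$-group and let $\Lambda$ be the projective space (for $p=2$) or lens space (for $p$ odd) of its regular representation. We split $H\wedge H$ into suspensions of finite modules, each cut out of copies of $H\wedge\Lambda^n_+$ by an idempotent that we specify (Theorem \ref{Finite}). As a consequence, if one records the homology of all the $\Lambda^n_+\wedge X$ together with that of $X$, then flatness is restored. There is a coaction, and the Adams spectral sequence has an $\Ext$ group as its $E_2$ page (Theorem \ref{Adams}).

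These results describe the dual Steenrod algebra relative to the Bredon homology of the spaces $B_GC_p^n$, or of the closed manifolds $\Lambda^n$. We do not compute that homology, which for $n=0$ is the homology of a point, and our finite summands need not be indecomposable.

The closest precedent for Theorem \ref{Universal} is the theorem of Hausmann-Schwede \cite{HS24b} that the representation graded Bredon homology rings of elementary abelian $2$-groups form the initial additively oriented algebra of their kind. That is a statement about coefficient rings, as is the appearance of \eqref{Arnold} in the work of Holler-Kriz \cite{HoK17,HoK20}, which we use. A universal property of a different type, as an $E_V$-algebra, holds for cyclic and dihedral $p$-groups and for no others \cite{Lev22}. The additive equivalence contained in Theorem \ref{Presentation} has the same summands as those of Mitchell-Priddy \cite{MP83} and Sankar \cite{San19}. We need it for a specific map, so we give a proof, using a detection argument of Sankar-Wilson \cite{SW21}.

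The paper is arranged as follows. Section \ref{Notations} fixes notation and section \ref{Geometric} collects facts on geometric fixed points. In section \ref{Classifying} we define logarithmic forms and treat the trivial group.

Section \ref{Summary} states the results. Section \ref{Decomposition} splits the homology of $B_GC_p$, section \ref{ProofSection} proves the presentation and the universal property, and section \ref{AdamsSection} treats the Adams spectral sequence. Appendix \ref{Steinberg} contains what we need about the Steinberg module.

\section{Conventions and notations}\label{Notations}

Throughout, $G$ is a finite group, $p$ is a prime and $k=\F_p$. We write $H^G_\bigstar$ for reduced Bredon homology and $H_*,H^*$ for ordinary mod $p$ homology and cohomology. The nonequivariant Eilenberg-MacLane spectrum is $Hk$, and $\cA_*=\pi_*(Hk\wedge Hk)$. We omit $\Sigma^\infty$ and put $X^h=F(EG_+,X)$.

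Rings, modules and their maps are taken in the homotopy category. The exceptions are Lemma \ref{Psi}, Theorems \ref{Finite} and \ref{Adams}, and sections \ref{Decomposition} and \ref{AdamsSection}, where $H$-modules are modules over the strictly commutative ring $G$-spectrum $H$. The two conventions give the same $H$-linear maps out of a module $H\wedge X$.

Let $C=C_p$ be the additive group of $k$ and $A_n=C^n$. The character group $A_n^\vee=\Hom(A_n,C)$ has the basis of projections $\chi_1,\dots,\chi_n$. The group $GL_n=\mathrm{Aut}(A_n^\vee)$ acts on the left on any contravariant functor of $A_n$, and $e_n\in k[GL_n]$ is the Steinberg idempotent (Appendix \ref{Steinberg}). In $A_2^\vee$ we put
\[
\alpha=\chi_1,\qquad\beta=\chi_2,\qquad\gamma=-\alpha-\beta,
\]
and $\sum_{\cyc}$ is the sum over the three cyclic permutations of $\alpha,\beta,\gamma$. Pullback along a character $\chi$ is denoted by the subscript $\chi$.

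For $p=2$ we have $H^*(BC)=k[y]$, and we set $x=1$. For $p$ odd, $H^*(BC)$ is exterior on $x$ and polynomial on $y$, with $|x|=1$ and $|y|=2$. In both cases $d=|y|$.\medbreak

To compare different groups we use global spectra, through the following facts from \cite[Chapters 4 and 5]{Sch18} (see also \cite{LNP25}).
\begin{itemize}
\item A global spectrum $X$ has an underlying $G$-spectrum $X_G$. The functor $X\mapsto X_G$ is symmetric monoidal, preserves sums, and has a lax symmetric monoidal right adjoint $N\mapsto\widehat N$. For $G$ trivial, $\widehat N$ is the Borel theory of $N$.
\item The functor $\pi^A_*$ is represented by a global classifying space $B_{gl}A_+$, whose underlying $G$-space is $B_GA_+$.
\item A homomorphism $f:K\to K'$ gives natural monoidal maps $f^*X_{K'}\to X_K$. These induce pullbacks $\pi_*^{K'}(X\wedge Y)\to\pi_*^K(X\wedge f^*Y)$ for based $K'$-spaces $Y$ and, if $f$ is onto, inflation maps $\Phi^{K'}X\to\Phi^KX$.
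\item The spectra $H$ underlie the commutative global ring spectrum $V\mapsto k[S^V]$, also denoted by $H$.
\end{itemize}

\section{Geometric fixed points}\label{Geometric}

\subsection{\texorpdfstring{The geometric fixed points of $H$}{The geometric fixed points of H}}
We use the following computation.

\begin{prop}[Holler-Kriz \cite{HoK17,HoK20}]\label{HollerKriz}
Let $E$ be an elementary abelian $p$-group of rank $\ell$. The map
\[
\pi_*\Phi^EH\to\pi_*\Phi^E(H^h)=H^{-*}(BE)[y_\chi^{-1}:\chi\neq0]
\]
is injective, and its source has Poincar\'e series $\prod_{i=0}^{\ell-1}\frac{1+(p^i-1)z}{1-z}$.
\end{prop}

The reduction to this case is known as well (see \cite{Kri20}).

\begin{lem}\label{Frattini}
If $K$ is not a $p$-group then $\Phi^KH=0$. If $K$ is a $p$-group with Frattini quotient $E$, then inflation $\Phi^EH\to\Phi^KH$ is an equivalence.
\end{lem}

\begin{proof}
In the first case $1\in\pi_0^KH$ is a transfer from a Sylow subgroup, which is proper. In the second, a subgroup of $K$ is proper exactly when its image in $E$ is. So the space $\tilde E\mathcal P$ defining $\Phi^K$ is inflated from the one defining $\Phi^E$. Inflation $H^E_*(Y)\to H^K_*(Y)$ is an isomorphism for all based $E$-complexes $Y$, because it is one on orbits.
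\end{proof}

Thus for a $p$-group $K$, the ring $\Phi^KH$ is connective with $\pi_0=k$, and inflation from the trivial group makes it an $Hk$-algebra. For an $H$-module $N$ we put
\[
\Psi^K_*N=\pi_*(Hk\wedge_{\Phi^KH}\Phi^KN),\qquad\text{so that}\quad\Psi^K_*(H\wedge X)=H_*(\Phi^KX).
\]
These are the modular fixed points of \cite{BG25}.

\begin{lem}\label{Psi}
Let $G$ be a $p$-group. A map of bounded below $H$-modules is an equivalence if it is an isomorphism on $\Psi_*^K$ for all $K\subseteq G$.
\end{lem}

\begin{proof}
Let $N$ be the cofiber. The lowest nonzero homotopy group of $\Phi^KN$ would also appear in $\Psi^K_*N$. So $\Phi^KN=0$ for all $K$.
\end{proof}

\subsection{\texorpdfstring{Global $H$-modules}{Global H-modules}}
The next proof follows an induction that Hausmann-Schwede use at $p=2$ \cite{HS24a,HS24b}.

\begin{lem}\label{Injective}
If $N$ is a global $H$-module and $A$ is an elementary abelian $p$-group, then $\pi_*^AN\to\pi_*\Phi^AN$ is injective.
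\end{lem}

\begin{proof}
Let $\lambda$ be the complex line on which $C$ acts by $p$-th roots of unity. There is a cofiber sequence $C_+\xrightarrow{i}S(\lambda)_+\xrightarrow{j}\Sigma C_+$. The invariant cellular chains of $S^\lambda$ have zero differential, so $H^C_*(S^\lambda)$ has a basis $a,\kappa,u$ in degrees $0,1,2$. Here $a$ is the Euler class and $u$ restricts to a nonequivariant generator. If $\partial$ is the boundary map to $H^C_{*-1}(S(\lambda)_+)$ and $1$ is the generator of $H_0^C(C_+)$, we may assume $\partial\kappa=i_*1$ and $j_*\partial u=1$.

Let $\psi_1,\dots,\psi_s$ be characters of $A$ and $V=\bigoplus\psi_l^*\lambda$. We claim that $\pi^A_*(N\wedge S^V)$ is spanned by the products
\[
\psi_1^*(w_1)\cdots\psi_s^*(w_s)\cdot v,\qquad w_l\in\{a,\kappa,u\},\quad v\in\pi_*^AN.
\]
We use induction on $s$, for all $A$ at once. Assume the claim for $s$ and add a character $\psi$. If $\psi=0$, multiplication by $\psi^*u$ is an isomorphism and we are done.

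Otherwise let $B=\ker\psi$. As $B$ is a retract of $A$, the restriction $\pi_*^AN\to\pi^B_*N$ is onto. By the claim for $B$, so is
\[
\pi_*^A(N\wedge S^V)\to\pi_*^B(N\wedge S^V)\cong\pi^A_*(N\wedge S^V\wedge\psi^*C_+).
\]
This map is multiplication by $\psi^*1$. The exact sequence of $i$ and $j$ now shows that $\pi_*^A(N\wedge S^V\wedge S(\psi^*\lambda)_+)$ is spanned by the classes $\partial(\psi^*\kappa\cdot v)$ and $\partial(\psi^*u\cdot v)$ with $v\in\pi_*^A(N\wedge S^V)$. The exact sequence of $S(\psi^*\lambda)_+\to S^0\to S^{\psi^*\lambda}$ then gives the claim for $s+1$. It also shows that multiplication by $\psi^*a$ is injective, since $\partial$ is onto.

Finally, $\pi_*\Phi^AN$ is the colimit of the groups $\pi^A_*(N\wedge S^V)$ along the maps $\psi^*a$ with $\psi\ne0$.
\end{proof}

\section{Equivariant classifying spaces}\label{Classifying}

Let $A$ be an elementary abelian $p$-group. The classifying space $B_GA$ of $G$-equivariant principal $A$-bundles has fixed points
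\begin{equation}\label{FixedPoints}
(B_GA)^K\simeq\mathrm{Map}(BK,BA)\simeq\Hom(K,A)\times BA.
\end{equation}
For a $G$-spectrum $N$ we define the \emph{regular} and the \emph{meromorphic} classes on $B_GA$ by
\[
\cO_*(A;N)=\pi_*^A\widehat N=[\Sigma^*B_GA_+,N]^G,\qquad\cM_*(A;N)=\pi_*\Phi^A\widehat N.
\]
Concretely, $\cM_*(A;N)$ is the colimit of the $N$-cohomology of the Thom spectra $(B_GA)^{-V}$, over the representations $V$ of $A$ with $V^A=0$.

Regular classes pull back along all homomorphisms and meromorphic classes along surjections. Both form graded commutative rings if $N$ is a commutative ring. There is a natural map $\cO_*\to\cM_*$. If $N$ is an $H$-module then $\widehat N$ is a global $H$-module, so this map is injective by Lemma \ref{Injective}, and we treat it as an inclusion.

\subsection{Logarithmic forms}
Let $T$ be the cofiber of $C_+\to S^0$. For a ring $G$-spectrum $R$ we have an exact sequence
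\begin{equation}\label{Residue}
\cO_1(C;R)\to\pi_1^C(\widehat R\wedge T)\xrightarrow{\partial}\pi_0^GR\xrightarrow{\mathrm{Tr}}\cO_0(C;R).
\end{equation}
Since $T^C=S^0$, the second group maps to $\cM_1(C;R)$.

\begin{defn}\label{DefForm}
Let $R$ be a commutative ring $G$-spectrum. A class $\omega\in\cM_1(C;R)$ has \emph{residue one} if it is the image of some $\tilde\omega\in\pi_1^C(\widehat R\wedge T)$ with $\partial\tilde\omega=1$. It is a \emph{logarithmic form} if moreover it is invariant under $\mathrm{Aut}(C)=k^\times$ and $\sum_{\cyc}\omega_\alpha\omega_\beta=0$ in $\cM_2(A_2;R)$.
\end{defn}

By \eqref{Residue}, two classes of residue one differ by the image of a regular class. If one exists then $\mathrm{Tr}(1)=0$, and restricting to the trivial subgroup of $C$ gives $p=0$ in $\pi_0^GR$.

The next lemma says that a zero cancels a simple pole.

\begin{lem}\label{Division}
Let $\omega$ have residue one, let $N$ be an $R$-module and let $\chi$ be a nonzero character of $A$. If $v\in\cO_*(A;N)$ restricts to zero on $\ker\chi$, then $\omega_\chi v$ is the image of a regular class.
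\end{lem}

\begin{proof}
The boundary of $\tilde\omega_\chi v\in\pi^A_{*+1}(\widehat N\wedge\chi^*T)$ in $\pi_*^{\ker\chi}\widehat N$ is the restriction of $v$, up to sign. So $\tilde\omega_\chi v$ lifts to $\pi^A_{*+1}\widehat N$.
\end{proof}

The ring $H$ has a logarithmic form $\omega_H$, constructed as follows. The invariant cellular chains of $S^{\infty\lambda}$ have zero differential, and $T$ is its $1$-skeleton. So there is a unique class in $H_1^C(T)$ with boundary $1$, and its image in $\pi_1\Phi^CH$ is nonzero. Under the embedding of Proposition \ref{HollerKriz} this image is $cx/y$ for some $c\in k^\times$. It is invariant under $k^\times$. It satisfies \eqref{Arnold} because
\[
x_\alpha x_\beta=x_\beta x_\gamma=x_\gamma x_\alpha\quad\text{and}\quad y_\alpha+y_\beta+y_\gamma=0.
\]
We let $\omega_H$ be its image under the global ring map $H\to\widehat{H_G}$.

The left and right units $\eta_L,\eta_R:H\to H\wedge H$ now give the regular class
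\[
\tau=\eta_R\omega_H-\eta_L\omega_H\in\cO_1(C;H\wedge H).
\]
The same difference can be formed globally, so for all $G$ the class $\tau$ comes from one global map $\Sigma B_{gl}C_+\to H\wedge H$.

\subsection{The case of the trivial group}
For trivial $G$, the class $\tau$ is a power series in $x,y$ with coefficients in $\cA_*$.

\begin{lem}\label{Generate}
The coefficients of $\tau$ generate the algebra $\cA_*$.
\end{lem}

\begin{proof}
By \cite{Mil58} we have $\eta_Ry=y+\sum_{i\geq1}\xi_iy^{p^i}$ and, for odd $p$, $\eta_Rx=x+\sum_{i\geq0}\tau_{(i)}y^{p^i}$, where the $\xi_i$ and $\tau_{(i)}$ generate $\cA_*$. Let $B$ be the subalgebra generated by the coefficients of $\tau$. The Laurent series
\[
\eta_Rx/\eta_Ry=x/y+c^{-1}\tau
\]
has coefficients in $B$. So does $1/\eta_Ry$: for $p=2$ it is the same series, and for odd $p$ it is the coefficient of $x$. Its leading coefficient is $1$, so $\eta_Ry$ has coefficients in $B$, and then so does $\eta_Rx$.
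\end{proof}

\begin{lem}\label{James}
A nonequivariant commutative ring spectrum $R$ with a class of residue one is a retract of an $Hk$-module.
\end{lem}

\begin{proof}
Let $\Xi$ be the cofiber of the transfer $BC_+\to S^0$. It is the homotopy orbit spectrum of $\Sigma DT$, where $DT$ is the dual of $T$. Hence $\pi_1^C(\widehat N\wedge T)=[\Xi,N]$ for every spectrum $N$, and $\partial$ is restriction to $S^0$.

Let $J$ be the free $E_1$-ring on the pointed spectrum $S^0\to\Xi$. Its James filtration has quotients $J_m/J_{m-1}=(\Sigma BC_+)^{\wedge m}$, and the projection of $\Xi^{\wedge m}$ to this quotient factors through $J_m$. The transfer is null in $R$, so $R\wedge\Xi\to R\wedge\Sigma BC_+$ has an $R$-linear section. Taking products shows that $R\wedge J_m\to R\wedge J_m/J_{m-1}$ has a section for every $m$. Therefore $R$ is a retract of $R\wedge J$.

The class $\tilde\omega_H:\Xi\to Hk$ extends to a ring map $J\to Hk$. So $\tilde\omega_H$ lifts to $J$, and by \eqref{Residue} $\tau$ lifts to $\cO_1(C;Hk\wedge J)$. By Lemma \ref{Generate}, $H_*J\to\cA_*$ is onto. By \cite[Theorem 4.4]{MM65}, $H^*J$ is then free over the Steenrod algebra. Since $J$ is connective of finite type with $p=0$, it is a wedge of suspensions of $Hk$. Thus $R\wedge J$ is an $Hk$-module.
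\end{proof}

\section{\texorpdfstring{The dual Steenrod algebra of $G$}{The dual Steenrod algebra of G}}\label{Summary}

We now state our results. The proofs occupy the next three sections.

\begin{thm}\label{Universal}
Let $G$ be a finite group and $R$ a commutative ring $G$-spectrum such that $\Phi^KR=0$ whenever $K\subseteq G$ is not a $p$-group. Then $f\mapsto f\omega_H$ is a bijection from the set of ring maps $H\to R$ to the set of logarithmic forms on $R$.
\end{thm}

The hypothesis is empty for $p$-groups. In general it is necessary for a ring map to exist, by Lemma \ref{Frattini}.\medbreak

To state the presentation, let $R$ be a commutative ring $G$-spectrum with a logarithmic form $\omega$. Put
\[
P_n=R\wedge(\Sigma B_GC_+)^{\wedge n}=R\wedge\Sigma^nB_GA_{n+},\qquad\T=\bigvee_{n\geq0}P_n,\qquad Q=\bigvee_{n\ge0}Q_n,
\]
where $Q_n$ is the summand of $P_n$ split off by $e_n$. An $R$-linear map $P_n\to N$ is the same as an element of $\cO_n(A_n;N)$. The tensor algebra $\T$ has a tautological class $\iota\in\cO_1(C;P_1)$, and the inclusion of $P_n$ is the class $\iota^{\times n}=\iota_{\chi_1}\cdots\iota_{\chi_n}$.

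Let $\bar\iota=e_1\iota$ be the average of $\iota$ over $k^\times$. Since $\gamma=-\beta$ on $\ker\alpha$, the class $\bar\iota_\beta-\bar\iota_\gamma$ vanishes there. By Lemma \ref{Division} we can choose
\[
\delta\in\cO_2(A_2;P_1)\quad\text{with image}\quad\sum_{\cyc}\omega_\alpha(\bar\iota_\beta-\bar\iota_\gamma)\in\cM_2(A_2;P_1).
\]
For $R=H$ there is only one choice. Our relations are
\[
r_1=\iota-\bar\iota,\qquad r_2=\iota_\alpha\iota_\beta+\iota_\beta\iota_\alpha,\qquad r_3=\sum_{\cyc}\iota_\alpha\iota_\beta+\delta.
\]
Each cross product $\iota^{\times i}\times r_l\times\iota^{\times j}$ is an $R$-linear map from some $P_n$ to $\T$. Let $r:\Rel\to\T$ be the wedge of all these maps.

Finally, let $t:\T\to R\wedge H$ be the $R$-algebra map that sends $\iota$ to the regular class $\omega_H-\omega\in\cO_1(C;R\wedge H)$. For $R=H$ this class is $\tau$.

\begin{thm}\label{Presentation}
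Let $G$ be a finite group and $R=H$. The sequence of $H$-modules
\[
\Rel\xrightarrow{\ r\ }\T\xrightarrow{\ t\ }H\wedge H\to0
\]
is split exact: $tr=0$, and there are $H$-linear maps $s,h$ with $ts=1$ and $st+rh=1$. The map $t$ restricts to an equivalence $Q\simeq H\wedge H$. In particular, as an $RO(G)$-graded Green functor,
\[
H_\bigstar H=\Big(\bigoplus_{n\geq0}H_{\bigstar-n}(B_GA_{n+})\Big)\Big/\,\mathrm{im}(r_*),
\]
with multiplication induced by the cross product. The right unit, coproduct, counit and conjugation are determined by
\[
\eta_R\omega_H=\eta_L\omega_H+\tau,\qquad\Delta\tau=\tau\otimes1+1\otimes\tau,\qquad\epsilon\tau=0,\qquad\mathrm{conj}(\tau)=-\tau.
\]
\end{thm}

\begin{rem}
For $G=C_2$ and $p=2$, take the generators $c,b$ of the cohomology of $B_{C_2}\Sigma_2$ that map to $u_\sigma y$ and $a_\sigma y+u_\sigma y^2$ in Borel cohomology (see \cite{Geo21}). There $\omega_H$ becomes $1/y=(a_\sigma+c)/b$. So $\tau$ combines the two Hu-Kriz series $\eta_Rc$ and $\eta_Rb$ into one.
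\end{rem}

For the rest of this section $G$ is a $p$-group, with real regular representation $\rho$. Let $L$ be the sign representation of $C$ if $p=2$, and $\lambda$ if $p$ is odd, so that $\dim L=d$. Put
\[
W=\rho\otimes L,\qquad\Lambda=S(W)/C.
\]
If $K\subseteq G$ has index $m$, then $\Lambda^K$ is a disjoint union of lens spaces $S(L^m)/C$ indexed by $\Hom(K,C)$. Hence
\[
H^*((\Lambda^n)^K)=k^{\Hom(K,A_n)}\otimes H^*(BA_n)/(y_{\chi_1}^m,\dots,y_{\chi_n}^m).
\]
Since $m$ is a power of $p$, the right side is a representation of $GL_n$.

Let $F_{n,j}$ be a wedge of copies of $H\wedge\Lambda^n_+$, indexed by the monomials of degree $j$ in $\chi_1,\dots,\chi_n$. The dual of $\Psi^K_*F_{n,j}$ is $\Sym^j(A_n^\vee)\otimes H^*((\Lambda^n)^K)$, on which $GL_n$ acts diagonally.

\begin{thm}\label{Finite}
Let $G$ be a $p$-group. The module $F_{n,j}$ has an idempotent endomorphism that induces $e_n$ on $\Sym^j(A_n^\vee)\otimes H^*((\Lambda^n)^K)$ for every $K\subseteq G$. Its image $X_{n,j}$ is a finite $H$-module, independent of the idempotent up to equivalence, and
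\[
H\wedge H\simeq\bigvee_{n,j\geq0}\Sigma^{n+jd\rho}X_{n,j}.
\]
\end{thm}

For an arbitrary finite group, $H\wedge H$ is a retract of the module induced from this wedge over a Sylow $p$-subgroup, because the index is invertible in $k$.\medbreak

Let $\cH$ be the full subcategory of the homotopy category of $H$-modules on the objects $H\wedge Z$, where
\[
Z=S^V\wedge D\big((G/K\times\Lambda^n)_+\big),
\]
$V$ is a virtual representation, $K\subseteq G$, $n\geq0$ and $D$ is duality. An $\cH$-module is an additive contravariant functor on $\cH$. A $G$-spectrum $X$ gives the $\cH$-module
\[
\HH X(Z)=[Z,H\wedge X]^G=H_V^K(\Lambda^n_+\wedge X),
\]
whose part with $n=0$ is the usual Mackey functor $H_\bigstar X$. The dual Steenrod algebra gives the bimodule $\Gamma(Z,Z')=[Z,H\wedge H\wedge Z']^G$.

\begin{thm}\label{Adams}
Let $G$ be a $p$-group. Each $\Gamma(Z,-)$ is projective, $-\otimes_\cH\Gamma$ is an exact comonad on $\cH$-modules, and $\HH X$ is naturally a comodule for it. For bounded below $X$, the $H$-based Adams spectral sequence has the form
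\[
E_2^{s,V}=\Ext^s_\Gamma(\HH S^V,\HH X)\implies\pi^G_{V-s}(X^\wedge_p)
\]
and converges conditionally.
\end{thm}

\section{\texorpdfstring{A decomposition of $B_GC_p$}{A decomposition of the classifying space}}\label{Decomposition}

In this section $G$ is a $p$-group and $R=H$. We use the model $B_GC=S(\infty W)/C$. Let $\theta_i\in H_i(BC)$ be the basis dual to the monomials in $x,y$. We normalize $y$ so that $\theta_{di}$ is the class of the standard cell $D(L^i)$, with its complex orientation if $p$ is odd.

\subsection{Splitting off lens spaces}
Classes like the following ones appear in \cite[Section 7]{BWZZ25}. We give a construction in order to have their fixed points at hand.

\begin{lem}\label{Classes}
There are classes $b_j\in H^G_{jd\rho}(B_GC_+)$, $j\geq0$, such that for $K\subseteq G$ of index $m$,
\[
\Psi^K_*(b_j)=[0]\otimes\theta_{djm}\in k[\Hom(K,C)]\otimes H_*(BC).
\]
\end{lem}

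\begin{proof}
Regard $L=\rho^G\otimes L$ as a summand of $W$. Let $Y_j\subseteq S(jW\oplus L)/C$ be the image of the hemisphere on which the last coordinate is real and nonnegative. For $j=0$ this is a point, and $b_0$ is its class. For $j>0$, $Y_j$ is obtained from $S(jW)/C$ by attaching the disk $D(jd\rho)$ along the quotient map
\[
q:S(jd\rho)=S(jW)\to S(jW)/C.
\]

We claim that $q$ kills the fundamental class in $H^G_{jd\rho-1}(S(jd\rho)_+)$, that is, the boundary of $1\in H^G_{jd\rho}(S^{jd\rho})$. The sum of the top cells is a class in $H^C_d(S^L)$ that restricts to a nonequivariant generator. The $j$-th power of its norm from $C$ to $G\times C$ lies in $H^{G\times C}_{jd\rho}(S^{jW})$ and restricts to a generator of $H^G_{jd\rho}(S^{jd\rho})=k$. So the fundamental class is restricted from $H^{G\times C}_{jd\rho-1}(S(jW)_+)$.

For finite complexes, $H$-module maps are chain homotopy classes of equivariant maps of cellular chains, since the maps between the modules $H\wedge(\text{orbit})_+$ are concentrated in degree $0$ and are the maps of permutation modules. As $C$ acts trivially on $S^{jd\rho}$, our class is therefore represented by a chain map with values in the $C$-invariant chains of $S(jW)$. The action of $C$ on $S(jW)$ is free, so $q$ sends these chains to multiples of $p$. This proves the claim.

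Hence $1\in H^G_{jd\rho}(S^{jd\rho})$ lifts to $H^G_{jd\rho}(Y_{j+})$. Let $b_j$ be the image of a lift in $B_GC$. The part of $Y_j^K$ indexed by $0\in\Hom(K,C)$ is the $djm$-skeleton of $BC$, with top cell $D(jd\rho)^K$. The other parts have dimension $djm-1$. The formula follows.
\end{proof}

\begin{prop}\label{Lens}
Pontryagin multiplication by the $b_j$ gives an equivalence
\[
\bigvee_{j\geq0}\Sigma^{jd\rho}H\wedge\Lambda_+\to H\wedge B_GC_+.
\]
\end{prop}

\begin{proof}
Let $K$ have index $m$. The homology of $\Lambda^K$ has basis $[\phi]\otimes\theta_i$ with $\phi\in\Hom(K,C)$ and $0\le i<dm$. For such $i$ we have $\theta_i\theta_{djm}=\theta_{i+djm}$, because $\binom{jm+a}{a}\equiv1\pmod p$ for $0\le a<m$. So the map is an isomorphism on $\Psi^K_*$, and Lemma \ref{Psi} applies.
\end{proof}

\begin{rem}
For $G=C_4$, the space $\Lambda$ consists of the first four cells in the decomposition of \cite{Geo21}. So the non-flat module computed there is a product of suspensions of the cohomology of one $3$-manifold.
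\end{rem}

\subsection{Splitting the Steinberg summands}

\begin{prop}\label{FiniteQ}
The modules $X_{n,j}$ of Theorem \ref{Finite} exist and are unique up to equivalence, and $Q_n\simeq\bigvee_j\Sigma^{n+jd\rho}X_{n,j}$.
\end{prop}

\begin{proof}
The $n$-th smash power of Proposition \ref{Lens} is an equivalence
\[
H\wedge B_GA_{n+}\simeq\bigvee_j\Sigma^{jd\rho}F_{n,j}.
\]
Let $\varepsilon_j$ be the endomorphism of $F_{n,j}$ given by the $j$-th diagonal block of $e_n$.

Fix $K$ of index $m$, and let $\mathfrak a\subseteq H^*((B_GA_n)^K)$ be the ideal generated by the classes $y_\chi^m$. By the proof of Proposition \ref{Lens}, $\Psi^K_*$ carries the wedge of the summands with index at most $j$ to the annihilator of $\mathfrak a^{j+1}$. The function $\chi\mapsto y_\chi^m$ is linear, so $GL_n$ preserves $\mathfrak a$ and
\[
\mathfrak a^j/\mathfrak a^{j+1}\cong\Sym^j(A_n^\vee)\otimes H^*((\Lambda^n)^K)
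\]
as representations. Thus $\Psi^K_*(e_n)$ is block triangular, and $\Psi_*^K(\varepsilon_j)$ is dual to the action of $e_n$ on this representation.

The endomorphism ring of $F_{n,j}$ is finite, so some positive power of $\varepsilon_j$ is idempotent. It has the same effect as $\varepsilon_j$ on every $\Psi^K_*$. Let $X_{n,j}$ be its image. Any other idempotent with this effect maps $X_{n,j}$ to its own image by an equivalence, by Lemma \ref{Psi}.

The composite $\bigvee_j\Sigma^{n+jd\rho}X_{n,j}\to P_n\to Q_n$ respects the filtrations on $\Psi_*^K$ and is an isomorphism on their associated graded groups. By Lemma \ref{Psi} it is an equivalence.
\end{proof}

\section{The presentation and the universal property}\label{ProofSection}

Now $G$ is any finite group, and $R$ is a commutative ring $G$-spectrum with a logarithmic form $\omega$. Let $i:Q\to\T$ be the inclusion and put
\[
\Theta_R=ti:Q\to R\wedge H.
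\]
We first show that $Q$ spans $\T$ modulo the relations, and then that $\Theta_R$ is an equivalence.

\subsection{Straightening}

\begin{lem}\label{Relations}
We have $tr=0$.
\end{lem}

\begin{proof}
As $R\wedge H$ is an $H$-module, we may compute with meromorphic classes. The class $v=t\iota=\omega_H-\omega$ is invariant under $k^\times$, so $t$ kills $r_1$. It kills $r_2$ by graded commutativity. Subtracting relation \eqref{Arnold} for $\omega$ from the one for $\omega_H=\omega+v$ gives
\[
0=\sum_{\cyc}(v_\alpha v_\beta+\omega_\alpha v_\beta+v_\alpha\omega_\beta)=\sum_{\cyc}v_\alpha v_\beta+\sum_{\cyc}\omega_\alpha(v_\beta-v_\gamma)=t(r_3).
\]
Since $t$ is multiplicative, it kills the cross products that make up $r$.
\end{proof}

\begin{lem}\label{Straightening}
There are $R$-linear maps $g:\T\to Q$ and $h:\T\to\Rel$ with $ig+rh=1$, such that $g$ is the identity on $P_0=Q_0$ and carries $P_n$ into $Q_1\vee\dots\vee Q_n$ for $n\geq1$. In particular $t=\Theta_Rg$.
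\end{lem}

\begin{proof}
Let $n\geq1$. Let $U\subseteq\cO_n(A_n;\T)$ be the sum of the image of $r$ and, if $n\geq2$, of $\cO_n(A_n;P_{n-1})$. It is a $k[GL_n]$-submodule. For an ordered basis $\psi_1,\dots,\psi_n$ of $A_n^\vee$, let $[\psi_1,\dots,\psi_n]$ be the class of $\iota_{\psi_1}\cdots\iota_{\psi_n}$ modulo $U$.

These symbols satisfy the three relations of Lemma \ref{Symbols}. The first comes from $r_1$ and the second from $r_2$. The third comes from $r_3$, since $\delta\times\iota^{\times(n-2)}$ lies in $\cO_n(A_n;P_{n-1})$. That lemma gives $\iota^{\times n}-e_n\iota^{\times n}\in U$.

In other words, the inclusion $P_n\to\T$ is a sum of $R$-linear maps that factor through $Q_n$, through $r$ and, if $n\geq2$, through $P_{n-1}$. This defines $g$ and $h$ on $P_n$ by induction on $n$. The last claim follows from Lemma \ref{Relations}.
\end{proof}

\subsection{\texorpdfstring{The case $R=H$}{The case R=H}}

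\begin{prop}\label{BasisH}
The map $\Theta_H$ is an equivalence for every finite group $G$.
\end{prop}

\begin{proof}
\emph{The trivial group.} By Lemma \ref{Generate}, $t$ is onto on homotopy groups. By Lemma \ref{Straightening}, so is $\Theta_H$. Its source and target have the same Poincar\'e series by \eqref{MitchellPriddy}, so it is an equivalence.

\emph{Elementary abelian groups.} Let $G=E$ be an elementary abelian $p$-group. We show that $\Phi^E\Theta_H$ is an equivalence, adapting the argument of \cite{SW21} for $C_p$.

If $Y$ is a finite $E$-spectrum then $(H\wedge Y)^h=H^h\wedge Y$. So the map $\pi_*\Phi^E(H\wedge Y)\to\pi_*\Phi^E((H\wedge Y)^h)$ is the injection of Proposition \ref{HollerKriz} tensored with $H_*(\Phi^EY)$. By Proposition \ref{Lens}, $Q$ is a retract of a wedge of such modules $H\wedge Y$. Projecting to the wedge summands shows that $\pi_*\Phi^EQ\to\pi_*\Phi^E(Q^h)$ is injective. The map $\Theta_H^h$ is an equivalence by the case of the trivial group. Therefore $\pi_*\Phi^E\Theta_H$ is injective.

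Let $f(z)$ and $a(z)$ be the Poincar\'e series of $\pi_*\Phi^EH$ and $\cA_*$. Since $\Phi^EH$ is a wedge of suspensions of $Hk$, the target $\pi_*\Phi^E(H\wedge H)$ has series $f(z)^2a(z)$. By \eqref{FixedPoints}, the series of the source is $f(z)$ times that of
\[
\bigoplus_n\Sigma^ne_n\big(k^{\Hom(E,A_n)}\otimes H^*(BA_n)\big).
\]
By Lemma \ref{Count} and Proposition \ref{HollerKriz}, the latter is $f(z)a(z)$. So $\pi_*\Phi^E\Theta_H$ is an isomorphism.

\emph{All finite groups.} Since $\tau$ is global, $\Theta_H$ underlies one global map for all $G$. We check that $\Phi^K\Theta_H$ is an equivalence for every finite $K$. If $K$ is not a $p$-group, both sides vanish by Lemma \ref{Frattini}.

Otherwise let $E$ be the Frattini quotient of $K$. Inflation $\Phi^EX\to\Phi^KX$ is an equivalence for $X=H$ by Lemma \ref{Frattini}, and for $X=B_{gl}A_{n+}$ by \eqref{FixedPoints}. This property passes to smash products, suspensions, sums and retracts. So inflation identifies $\Phi^K\Theta_H$ with the equivalence $\Phi^E\Theta_H$.
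\end{proof}

Propositions \ref{FiniteQ} and \ref{BasisH} together prove Theorem \ref{Finite}.

\subsection{The general case}

\begin{prop}\label{BasisR}
If $\Phi^KR=0$ whenever $K$ is not a $p$-group, then $\Theta_R$ is an equivalence.
\end{prop}

\begin{proof}
We first smash on the left with $H$. Put $R'=H\wedge R$ and $Q'_n=H\wedge Q_n$. Let $\tau'\in\cO_1(C;R'\wedge H)$ be the image of $\tau$ under the inclusion of the two outer factors, and let $\nu=\omega_H-\omega\in\cO_1(C;R')$. The map
\[
H\wedge\Theta_R:\bigvee_nQ'_n\to R'\wedge H
\]
is defined by the products $(\tau'+\nu)^{\times n}$. The map $\Theta'$ with the same source and target defined by the products $\tau'^{\times n}$ is $R\wedge\Theta_H$, with the factors reordered. It is an $R'$-linear equivalence by Proposition \ref{BasisH}.

Let $N_m$ be the summand of $R'\wedge H$ that corresponds to $Q'_0\vee\dots\vee Q'_m$ under $\Theta'$. By Lemma \ref{Straightening} for $H$, we have $\tau'^{\times m}\in\cO_m(A_m;N_m)$. The groups $\cO_*(-;N_m)$ are closed under pullback and under multiplication by $\cO_*(-;R')$. Expanding the product therefore gives
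\[
(\tau'+\nu)^{\times n}-\tau'^{\times n}\in\cO_n(A_n;N_{n-1}).
\]
So $\Theta'^{-1}\circ(H\wedge\Theta_R)$ is triangular with identities on the diagonal, and $H\wedge\Theta_R$ is an equivalence.

Let $Y$ be the cofiber of $\Theta_R$. If $K$ is not a $p$-group then $\Phi^KY=0$ by hypothesis. Let $K$ be a $p$-group. We have shown that $\Phi^KH\wedge\Phi^KY=0$, so $\Phi^KY$ is $Hk$-acyclic.

Let $R_0$ be the underlying nonequivariant ring of $\widehat R$. The map from $\widehat R$ to the Borel theory of $R_0$ gives $R_0$ a class of residue one. Inflation followed by the counit is a ring map $R_0\to\Phi^K\widehat R\to\Phi^KR$, so $\Phi^KR$ has such a class too. By Lemma \ref{James}, $\Phi^KR$ is a retract of an $Hk$-module. Hence so are the source and target of $\Phi^K\Theta_R$, and $\Phi^KY$ is $Hk$-local. Being acyclic, it is zero. Thus $Y=0$.
\end{proof}

\subsection{Conclusion of the proofs}

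\begin{proof}[Proof of Theorem \ref{Universal}]
Let $\omega$ be a logarithmic form on $R$. Let $\pi:\T\to P_0=R$ be the projection, which is a ring map. By Proposition \ref{BasisR}, $t$ has the $R$-linear section $s=i\Theta_R^{-1}$. Define $\varphi=\pi s:R\wedge H\to R$. Lemma \ref{Straightening} gives
\[
\varphi t=\pi i\Theta_R^{-1}\Theta_Rg=\pi ig=\pi.
\]
Since $t$ and $\pi$ are ring maps and $t\wedge t$ has a section, $\varphi$ is a ring map. Let $f:H\to R$ be its restriction. Then $f\omega_H-\omega$ is the image of $\varphi t(\iota)=\pi(\iota)=0$. This proves surjectivity.

Suppose that $f':H\to R$ is any ring map with $f'\omega_H=\omega$, and let $\varphi':R\wedge H\to R$ be the induced $R$-algebra map. The regular class $\varphi't(\iota)$ has image $f'\omega_H-\omega=0$ in $\cM_1(C;R)$. As $f'$ makes $R$ an $H$-module, $\varphi't(\iota)=0$. Hence $\varphi't=\pi$, so $\varphi'=\pi s=\varphi$ and $f'=f$.
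\end{proof}

\begin{proof}[Proof of Theorem \ref{Presentation}]
Take $s=i\Theta_H^{-1}$ and take $h$ from Lemma \ref{Straightening}. Then $ts=1$ and $st+rh=ig+rh=1$, while $tr=0$ by Lemma \ref{Relations}. Any additive functor preserves these identities, which gives the formula for $H_\bigstar H$.

Let $\omega_0,\omega_1,\omega_2$ be the forms on $H\wedge H\wedge H$ that come from the three factors. Then
\[
\Delta\tau=\omega_2-\omega_0=(\omega_1-\omega_0)+(\omega_2-\omega_1)=\tau\otimes1+1\otimes\tau.
\]
This holds for meromorphic classes, hence for regular ones by Lemma \ref{Injective}. The other formulas follow from the definition of $\tau$ in the same way. Each structure map is a ring map with prescribed restriction to the left factor $H$ of $H\wedge H$ (or is $\eta_R$ itself), so by Theorem \ref{Universal} the formulas determine them.
\end{proof}

\section{The Adams spectral sequence}\label{AdamsSection}

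In this section $G$ is a $p$-group and we prove Theorem \ref{Adams}. Once Theorem \ref{Finite} is available, the arguments are the standard ones.

\subsection{\texorpdfstring{The $E_2$ page}{The E2 page}}
For an $H$-module $N$, let $\underline N$ be the $\cH$-module $Z\mapsto[Z,N]^G$. Smashing a module map $H\wedge Z'\to N$ with $H$ and composing gives a natural map
\begin{equation}\label{Kunneth}
\underline N\otimes_\cH\Gamma(Z,-)\to[Z,H\wedge N]^G.
\end{equation}
We have $H\wedge N=(H\wedge H)\wedge_HN$, and by conjugation Theorem \ref{Finite} also describes $H\wedge H$ as a right module. So the target of \eqref{Kunneth}, as a functor of $N$, is a retract of a direct sum of functors
\[
N\mapsto[Z,S^{n+jd\rho}\wedge\Lambda^n_+\wedge N]^G=\underline N(Z''),\qquad Z''=Z\wedge S^{-n-jd\rho}\wedge D(\Lambda^n_+).
\]
Each $H\wedge Z''$ belongs to $\cH$. Thus $\Gamma(Z,-)$ is a retract of a sum of corepresentable functors, so it is projective, and \eqref{Kunneth} is an isomorphism by the Yoneda lemma.

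Through this isomorphism, the maps
\[
H\wedge S^0\wedge H\to H\wedge H\wedge H,\qquad H\wedge H\to H,\qquad H\wedge S^0\wedge X\to H\wedge H\wedge X
\]
define a comultiplication and a counit on $\Gamma$ and a coaction on $\HH X$. The comonad $-\otimes_\cH\Gamma$ is exact, so its comodules form an abelian category with enough injectives.

The forgetful functor and its right adjoint $M\mapsto M\otimes_\cH\Gamma$ are both exact, and $\HH S^V$ is a representable $\cH$-module. Hence $\Ext^s_\Gamma(\HH S^V,M\otimes_\cH\Gamma)$ is $M(S^V)$ for $s=0$ and vanishes for $s>0$.

Put $N^s=H^{\wedge(s+1)}\wedge X$. The augmented complex $\HH X\to\HH N^\bullet$ is exact, since multiplication on $H$ gives a contraction. By \eqref{Kunneth}, $\HH N^s=\underline{N^s}\otimes_\cH\Gamma$. So $\Ext^*_\Gamma(\HH S^V,\HH X)$ is the cohomology of $\pi_V^GN^\bullet$, which is the $E_2$ page.

\subsection{Convergence}
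Let $I$ be the fiber of $S^0\to H$. It is connective, because the Burnside Mackey functor surjects onto $\underline k$. The spectral sequence converges conditionally to the limit of the cofibers of $I^{\wedge s}\wedge X\to X$. Each cofiber is killed by a power of $p$, so this limit is $p$-complete. It remains to show that the tower $I^{\wedge s}\wedge X/p$ has trivial limit.

The spectra $Y$ for which the tower $I^{\wedge s}\wedge Y$ has pro-zero homotopy Mackey functors are closed under extensions and include the $H$-modules. Let $\mathfrak j$ be the kernel of the map from the Burnside Mackey functor to $\underline k$, and let $M$ be a Mackey functor killed by $p^2$. By the Frobenius relation, $\mathfrak j^lM$ is generated by the groups $\mathfrak j(G/K)^lM(G/K)$. These vanish for large $l$, since the Burnside ring of a $p$-group is local Artinian modulo $p^2$. So $M$ has a finite filtration whose quotients are $\underline k$-modules.

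The homotopy Mackey functors of $X/p$ are killed by $p^2$, and $X$ is bounded below. Hence the tower is pro-zero for every Postnikov section $Y$ of $X/p$. Since $I$ is connective, the $l$-th homotopy Mackey functor of $I^{\wedge s}\wedge X/p$ is unchanged if we replace $X/p$ by its $l$-th Postnikov section. So the limit is trivial, which completes the proof of Theorem \ref{Adams}.

\appendix

\section{The Steinberg module}\label{Steinberg}

Let $B_n\subseteq GL_n$ be the stabilizer of the flag defined by $\chi_1,\dots,\chi_n$, let $U_n$ be its unipotent subgroup, and let $\Sigma_n$ permute the $\chi_i$. The element
\[
e_n=\frac1{[GL_n:U_n]}\sum_{w\in\Sigma_n,\ b\in B_n}\mathrm{sgn}(w)\,wb
\]
is idempotent, and $\St_n=k[GL_n]e_n$ is the Steinberg module, of dimension $p^{\binom n2}$ \cite{Ste56}. It is the top homology of the Tits building, with $e_n$ corresponding to the apartment of the basis $\chi_1,\dots,\chi_n$. For any module $M$ we have $e_nM=\Hom_{GL_n}(\St_n,M)$.

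The following is a form of the classical presentation by modular symbols (compare \cite{LS76}).

\begin{lem}\label{Symbols}
Let $M$ be a $k[GL_n]$-module with elements $[\psi_1,\dots,\psi_n]$ that depend equivariantly on an ordered basis of $A_n^\vee$. Suppose that:
\begin{enumerate}
\item multiplying an entry by an element of $k^\times$ does not change the symbol;
\item exchanging two adjacent entries changes its sign;
\item $[\psi,\psi',\dots]+[\psi',\psi'',\dots]+[\psi'',\psi,\dots]=0$ if $\psi+\psi'+\psi''=0$ and the remaining entries agree.
\end{enumerate}
Then $e_n[\chi_1,\dots,\chi_n]=[\chi_1,\dots,\chi_n]$.
\end{lem}

\begin{proof}
We may assume that $M$ is the universal such module. The apartment classes satisfy the three relations, so $M$ surjects onto $\St_n$, with $[\chi_1,\dots,\chi_n]\mapsto e_n$. It suffices to show that $\dim M\le p^{\binom n2}$.

Define the height of $\psi\neq0$ as the largest $i$ such that $\chi_i$ occurs in $\psi$. If two entries of a symbol have the same height, move them to the front and rescale them so that their sum has smaller height. Relation (3) then expresses the symbol by two symbols of smaller total height. So $M$ is spanned by the symbols in which $\psi_i$ has height $i$ and leading coefficient $1$. There are $p^{\binom n2}$ of these.
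\end{proof}

Let $a_n(z)$ be the Poincar\'e series of $e_nH^*(BA_n)$, and $a(z)$ that of $\cA_*$. Mitchell-Priddy \cite[Theorem A]{MP83} filter $Hk$ with quotients the $n$-fold suspensions of the Steinberg summands of $BA_{n+}$, and this filtration induces the length filtration of the Steenrod algebra. In particular,
\begin{equation}\label{MitchellPriddy}
\sum_{n\geq0}z^na_n(z)=a(z).
\end{equation}
The next count is a numerical version of the fixed point computations in \cite{San19}.

\begin{lem}\label{Count}
If $E$ is elementary abelian of rank $\ell$, the Poincar\'e series of $\bigoplus_n\Sigma^ne_n\big(k^{\Hom(E,A_n)}\otimes H^*(BA_n)\big)$ is
\[
a(z)\prod_{i=0}^{\ell-1}\frac{1+(p^i-1)z}{1-z}.
\]
\end{lem}

\begin{proof}
The orbits of $GL_n$ on $\Hom(E,A_n)$ are classified by kernels. So for $s\leq n$ the number of orbits of maps of rank $s$ is the Gaussian binomial coefficient $\binom\ell s_p$. Each has stabilizer conjugate to the pointwise stabilizer $\Pi'$ of $A_s\subseteq A_s\times A_{n-s}$, and contributes $\Hom_{\Pi'}(\St_n,H^*(BA_n))$.

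Let $\Pi$ be the parabolic subgroup that preserves $A_s$. The restriction of $\St_n$ to $\Pi$ is induced from the representation $\St_s\otimes\St_{n-s}$ of the Levi subgroup $GL_s\times GL_{n-s}$. (This is \cite[Proposition 6.3.3]{Car85} for characters, and both modules are projective.) By Mackey's formula, the restriction to $\Pi'$ is a sum of $p^{\binom s2}$ copies of $\mathrm{Ind}_{GL_{n-s}}^{\Pi'}\St_{n-s}$.

Since $H^*(BA_n)=H^*(BA_s)\otimes H^*(BA_{n-s})$, each orbit of rank $s$ contributes the series $p^{\binom s2}(1-z)^{-s}a_{n-s}(z)$. By \eqref{MitchellPriddy} and the Gaussian binomial theorem, the total is
\[
a(z)\sum_{s=0}^\ell\binom\ell s_pp^{\binom s2}\Big(\frac z{1-z}\Big)^s=a(z)\prod_{i=0}^{\ell-1}\Big(1+\frac{p^iz}{1-z}\Big).\qedhere
\]
\end{proof}

\end{document}
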